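\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.78,hscale=0.76]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
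\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\title{Slope by slope estimates for Betti numbers of étale sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hu and Teyssier bounded the Betti numbers of an étale sheaf in characteristic $p>0$ by its rank times a polynomial in its highest slope. We show that every slope can be counted separately. For a local system on $\bA^n$ with logarithmic slopes $\lambda_1,\dots,\lambda_r$ at infinity, we prove the optimal inequality $h^j\leq\sum_i\max(0,\lambda_i-1)^j$ for $j\geq1$. We deduce estimates of the same shape for constructible sheaves in proper families, uniformly in $p$. On a smooth projective variety, we identify the optimal leading term: it is the sum of the volumes of the divisors formed by the slopes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
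\tableofcontents

\section{Introduction}

Let $X$ be a smooth proper variety of dimension $n$ over an algebraically closed field $k$ of characteristic $p>0$. Let $D$ be a reduced divisor and let $\cL$ be a local system of rank $r$ on $U:=X-D$. The theory of Abbes and Saito \cite{AS} attaches to each component $Z$ of $D$ the logarithmic slopes
$$\lambda_{Z,1}\geq\dots\geq\lambda_{Z,r}\geq0$$
of $\cL$, listed with multiplicity. Put $\lambda_i:=\max_Z\lambda_{Z,i}$. On a curve, the slopes determine the Euler characteristic through the Grothendieck--Ogg--Shafarevich formula. In higher dimension they do not, and one can only ask for inequalities.

For Artin--Schreier sheaves, such inequalities go back to Bombieri \cite{Bo}, Adolphson--Sperber \cite{AdSp} and Katz \cite{Ka01}, with recent progress by Zhang \cite{Zh} and Wan--Zhang \cite{WZ}. For arbitrary $\cL$, Hu and Teyssier \cite[Theorem 1.1]{HT} proved that $h^j(U,\cL)\leq r\cdot P_j(\lambda_1)$, where $P_j$ is a polynomial of degree $\min(j,2n-j)$ depending only on $(X,D)$. This bound treats all $r$ slopes as if they were equal to the highest one.

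The purpose of this paper is to remove this loss and to find the optimal constants. The following theorem does the former.

\begin{theorem}\label{thm_smooth}
There is a constant $C$ depending only on $(X,D)$ such that for every $\cL$ and every $0\leq j\leq 2n$, we have
$$h^j(U,\cL)\leq C\sum_{i=1}^r(1+\lambda_i)^{\min(j,2n-j)}.$$
\end{theorem}

On $\bA^n$, Hu and Teyssier obtain $h^j\leq r\cdot b_j(\lambda_1)$ for recursively defined $b_j\in\mathbb N[x]$, such as $b_2=x^2+7x+9$ \cite[Theorem 1.3]{HT}. Here is the optimal statement. We write $x_+:=\max(x,0)$.

\begin{theorem}\label{thm_affine}
Let $\cL$ be a local system on $\bA^n$ with logarithmic slopes $\lambda_1,\dots,\lambda_r$ along the hyperplane at infinity. Then
\begin{equation}\label{eq_individual}
h^j(\bA^n,\cL)\leq\sum_{i=1}^r(\lambda_i-1)_+^{\,j}\qquad(1\leq j\leq n)
\end{equation}
and
\begin{equation}\label{eq_total}
\sum_{j=0}^nh^j(\bA^n,\cL)\leq\sum_{i=1}^r\max(1,\lambda_i-1)^n.
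\end{equation}
\end{theorem}

For each $j$, the inequality \eqref{eq_individual} is an equality for sheaves whose slopes range over a dense subset of $[1,\infty)$, see Example \ref{ex_sharp}. It also implies the rank-free bound $h^j\leq\mathrm{sw}(\cL)^j$ for $j\geq 1$, where $\mathrm{sw}(\cL)=\sum_i\lambda_i$ is the Swan conductor.

On other varieties, the leading term is governed by the \emph{slope divisors}
$$R_i(\cL):=\sum_Z\lambda_{Z,i}\cdot Z\qquad(1\leq i\leq r).$$
Recall that the volume of a $\mathbb Q$-divisor $R$ is $\vol(R)=\lim n!\,h^0(X,mR)/m^n$.

\begin{theorem}\label{thm_volume}
Assume that $X$ is projective.
\begin{enumerate}
\item For every $\varepsilon>0$, there is a constant $C$ depending only on $(X,D,\varepsilon)$ such that for every $\cL$, we have
$$\sum_jh^j(U,\cL)\leq\sum_{i=1}^r\vol(R_i(\cL))+(\varepsilon\lambda_1^n+C)\cdot r.$$
\item For every effective $\mathbb Q$-divisor $R$ supported on $D$, there are rank one Artin--Schreier sheaves $\cL_m$ on $U$ with $R_1(\cL_m)\leq mR$ and
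$$\lim_{m\to\infty}h^n(U,\cL_m)/m^n=\vol(R).$$
\end{enumerate}
\end{theorem}

No positivity is required of $D$, and no cleanliness of $\cL$. By taking direct sums in (2), we see that the main term in (1) cannot be improved. In particular, the infimum of the possible leading coefficients of Hu and Teyssier's polynomial $P_n$ is $\vol(D)$.

For singular schemes and constructible sheaves, Hu and Teyssier bound the highest slope on curves by means of a coherent sheaf. We bound the whole Newton polygon in the same way. Let $\mathbb Q_+[\mathrm{Coh}(X)]$ be the set of formal combinations of coherent sheaves with non-negative rational coefficients. If $\Gamma$ is a smooth curve and $x\in\Gamma$, let $\mathrm{tl}_x$ be the length of the torsion at $x$, extended linearly to $\mathbb Q_+[\mathrm{Coh}(\Gamma)]$.

\begin{definition}\label{def_bounded}
Let $X$ be a scheme of finite type over $k$. A constructible sheaf $\cF$ on $X$ has \emph{slopes bounded by} $\cE_1,\dots,\cE_r\in\mathbb Q_+[\mathrm{Coh}(X)]$ if its stalks have dimension at most $r$ and the following holds. For every morphism $\gamma:\Gamma\to X$ from a smooth curve, every $x\in\Gamma$ and every $a\leq r$, the sum of the $a$ highest logarithmic slopes of $\gamma^*\cF$ at $x$ (padded with zeros) is at most $\sum_{i\leq a}\mathrm{tl}_x(\gamma^*\cE_i)$.
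\end{definition}

\begin{theorem}\label{thm_general}
Let $S$ be a noetherian scheme, let $X\to S$ be proper with fibres of dimension $\leq n$, and let $\Sigma$ be a finite stratification of $X$. There are a constant $C$ and a linear function $\mu:\mathbb Q_+[\mathrm{Coh}(X)]\to\mathbb Q_+$ with the following property. Let $\bar s\to S$ be a geometric point of any positive characteristic. Let $\cF$ be a $\Sigma_{\bar s}$-constructible sheaf on $X_{\bar s}$ with slopes bounded by the pullbacks of $\cE_1,\dots,\cE_r\in\mathbb Q_+[\mathrm{Coh}(X)]$. Then for $0\leq j\leq2n$, we have
$$h^j(X_{\bar s},\cF)\leq C\sum_{i=1}^r(1+\mu(\cE_i))^{\min(j,2n-j)}.$$
\end{theorem}

The main theorem of \cite{HT} (Theorem 1.6 there) corresponds to the case where $S$ is of finite type over a perfect field of characteristic $p$ and $\cE_1=\dots=\cE_r$. Theorem \ref{thm_general} also applies over $\mathbb Z$, and the bound is then independent of $p$.

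\begin{remark}
We do not know whether the error term in Theorem \ref{thm_volume}(1) can be replaced by $C\sum_i(1+\lambda_i)^{n-1}$. By Theorem \ref{thm_affine}, it can for $\bP^n$ and a hyperplane.
\end{remark}

\subsection*{On the proofs}
As in \cite{HT}, we twist by Artin--Schreier sheaves and work near general points at infinity. In \cite{HT}, the twist dominates all the slopes at once. We instead twist by $\sum_j(a_jx_j^{t_j}+b_jx_j)$ and raise the exponents one at a time. A nearby cycle computation shows that once a slope has been overtaken, it makes the middle Betti number grow at least as fast as a constant summand would. When all slopes are overtaken, the characteristic cycle bounds that Betti number from above. Subtracting the growth gives Theorem \ref{thm_affine} up to lower order terms. These disappear after pulling back by $x\mapsto x^q-x$ and letting $q\to\infty$.

The other theorems follow by pushing forward along finite étale maps to $\bA^n$ of the form $g^q+x$. The term $-1$ in \eqref{eq_individual} is what makes $q$, hence $p$, cancel from the resulting bounds.

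Several tools are borrowed. Finite étale maps to affine space were constructed by Kedlaya \cite{Ke}, see also Achinger \cite{Ac}, and are used in \cite{HT}. The radicial base change in Proposition \ref{prop_phase} follows \cite[\S5]{HT}, where it is attributed to Saito. The specialization argument of Lemma \ref{lem_fourier} is standard for exponential sums, see for instance \cite{FW}. Lemma \ref{lem_polygon} adapts the twisting method of Hu \cite{Hu}.

\subsection*{Linear overview}
Section 2 describes slopes in terms of polydiscs. Section 3 contains the local computations, and Section 4 the growth estimate. Section 5 proves Theorem \ref{thm_affine}. Section 6 proves Theorems \ref{thm_general} and \ref{thm_smooth}. Section 7 proves Theorem \ref{thm_volume}.

\begin{notation}
The coefficient field $\Lambda$ is either finite of characteristic $\ell\neq p$ or $\overline{\mathbb Q}_\ell$. No constant depends on it. On a smooth variety, reducing a lattice modulo $\ell$ preserves the slopes and the Euler characteristic, and does not decrease the Betti numbers. So in the proofs $\Lambda$ is finite. We enlarge it and fix a non-trivial character $\mathbb F_p\to\Lambda^\times$.

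The Artin--Schreier sheaf of a function $f$ is $\cN(f)$. The hyperplane at infinity of $\bA^n\subset\bP^n$ is $H$. We put $b_c:=\sum_jh^j_c$. A local system and its dual have the same slopes, so Poincaré duality lets us pass freely between $h^j$ and $h_c^{2n-j}$.
\end{notation}

\section{Slopes of étale sheaves}

In this section $X$ is a smooth variety, $Z$ is a prime divisor and $\cL$ is a local system of rank $r$ on a dense open subset of $X$.

\begin{recollection}[\cite{AS}, see also {\cite[\S2]{Hu}}]\label{rec_slopes}
Besides its logarithmic slopes, $\cL$ has non-logarithmic slopes $c_{Z,1}\geq\dots\geq c_{Z,r}\geq1$. They satisfy
$$\lambda_{Z,i}\leq c_{Z,i}\leq\lambda_{Z,i}+1,$$
and the second inequality is an equality if $X$ is a curve. The \emph{conductor} is $c_{Z,1}$ and the \emph{total dimension} is $\sum_ic_{Z,i}$. A tame extension of the local field multiplies logarithmic slopes by its ramification index.

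Tensoring with a rank one sheaf of slope $t$ replaces each slope $s$ by a number at most $\max(s,t)$. This holds for both kinds of slopes. The logarithmic slope of $\cN(f)$ is at most the order of the pole of $f$. On a curve, if this order $t$ is positive and prime to $p$, then for all but finitely many $a\in k$ the logarithmic slopes of $\cL\otimes\cN(af)$ are exactly the $\max(\lambda_{Z,i},t)$. Indeed, the sheaves $\cN(af)$ induce distinct characters of the $t$-th ramification group.

The slope decompositions exist over the henselization at the generic point of $Z$, so they spread out. Hence there is a dense open subset $Z^\circ\subset Z$ such that, étale locally around each point of $Z^\circ$, the sheaf $\cL$ is locally constant off $Z$ and is a direct sum of sheaves with only one slope. This again holds for both kinds of slopes.
\end{recollection}

\begin{recollection}\label{rec_semicontinuity}
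Let $\cL$ be locally constant off a reduced divisor $D$. Let $h:Y\to X$ be a morphism of smooth varieties such that $h^*D$ is a divisor. Then the conductor divisor $\sum_Zc_{Z,1}Z$ of $h^*\cL$ is at most the pullback of that of $\cL$ \cite[Theorem 1.4]{Hu}. The same holds for total dimensions \cite[Theorem 4.2]{HY}, and for $\sum_Z\lambda_{Z,1}Z$ if $D$ is smooth \cite[Theorem 1.5]{Hu}. Total dimension is preserved by restriction to a curve crossing $D$ at a general point in a general direction \cite[Corollary 3.9]{Sa17a}.

Applying these facts to the summands of Recollection \ref{rec_slopes} gives the following.
\begin{enumerate}
\item If $h$ is smooth, or is the inclusion of a general linear subspace of positive dimension in $X=\bP^n$, then the $i$-th slope of $h^*\cL$ along a component of $h^{-1}(Z)$ is at most the $i$-th slope of $\cL$ along $Z$.
\item On a general line of $X=\bP^n$, the logarithmic slopes of $\cL$ at a point of $Z$ are the $c_{Z,i}-1$.
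\end{enumerate}
\end{recollection}

\begin{recollection}\label{rec_discs}
Let $K_Z$ be the completion of $k(X)$ along $Z$, and let $\Omega$ be a completed algebraic closure of $K_Z$. The inclusion $k(X)\subset\Omega$ defines the \emph{tautological point} $P\in X(\Omega)$. Choose étale coordinates $z,u_2,\dots,u_n$ at the generic point of $Z$, with $z$ an equation of $Z$, and put $\rho:=|z(P)|<1$. These coordinates identify the points having the same reduction as $P$ with an open unit polydisc. For rational $s>0$, consider in it the closed polydisc
$$B_Z(s):=\{|z/z(P)-1|\leq\rho^s,\ |u_j-u_j(P)|\leq\rho^s\}.$$
Equivalently, $B_Z(s)$ is the set where $|\varphi/\varphi(P)-1|\leq\rho^s$ for all $\varphi\in k(X)^\times$. If $s$ is not a logarithmic slope, then
\begin{equation}\label{eq_discs}
\dim H^0(B_Z(s),\cL)=\#\{i:\lambda_{Z,i}<s\}.
\end{equation}

This is the geometric form of the definition of Abbes and Saito. Indeed, the non-logarithmic ramification group of index $s$ is the monodromy group on the polydisc of radius $\rho^s$ in all coordinates, see \cite{AS} and \cite[\S1.1]{Sa09}. Apply this after adjoining $z^{1/e}$, with $e$ prime to $p$. The polydisc of index $es$ then maps isomorphically onto a polydisc lying between $B_Z(s)$ and $B_Z(s-1/e)$, and the non-logarithmic slopes are within $1$ of the $e\lambda_{Z,i}$. Letting $e\to\infty$ gives \eqref{eq_discs}.

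For $H\subset\bP^n$ and affine coordinates $x_1,\dots,x_n$, we have $|x_j(P)|=\rho^{-1}$ and
\begin{equation}\label{eq_ballH}
B_H(s)=\{|x_j-x_j(P)|\leq\rho^{s-1}\text{ for all }j\}.
\end{equation}
\end{recollection}

For a power $q$ of $p$, let $\wp_q:\bA^n\to\bA^n$ be the map $(x_j)\mapsto(x_j^q-x_j)$.

\begin{lemma}\label{lem_lang}
For every local system $\cL$ on $\bA^n$, we have
$$\lambda_{H,i}(\wp_q^*\cL)\leq1+q(\lambda_{H,i}(\cL)-1)_+.$$
\end{lemma}

\begin{proof}
The map $\wp_q$ sends the tautological point of $H$ to a tautological point of $H$, and replaces $\rho$ by $\rho^q$. It is additive, and it preserves every polydisc of radius $<1$ centred at $0$. By \eqref{eq_ballH}, it thus sends $B_H(1+q\sigma)$ into $B_H(1+\sigma)$ for every $\sigma>0$. Pullback is injective on sections over a connected space, so \eqref{eq_discs} concludes.
\end{proof}

Now let $U\subset X$ be open and let $y:U\to\bA^n$ be finite étale. Let $\mathcal Z$ be a set of prime divisors of $X$ which the rational map $y$ sends onto $H$. For $Z\in\mathcal Z$, let $e_Z$ and $f_Z$ be the ramification index and the residue degree of $K_Z/K_H$. The $K_H$-embeddings of $K_Z$ in $\Omega$ give $e_Zf_Z$ tautological points of $Z$ above the tautological point $P$ of $H$. All the points obtained in this way are distinct.

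\begin{lemma}\label{lem_push}
Let $\cL$ be a local system on $U$.
\begin{enumerate}
\item Assume that through each of these points, $y$ has a section over $B_H(s)$ with values in the corresponding polydisc $B_Z(s_Z)$. Then
$$\dim H^0(B_H(s),y_*\cL)\geq\sum_{Z\in\mathcal Z}e_Zf_Z\dim H^0(B_Z(s_Z),\cL).$$
\item There is a constant $C$ independent of $\cL$ such that for every real $s$, the number of logarithmic slopes $\leq s$ of $y_*\cL$ along $H$ is at least
$$\sum_{Z\in\mathcal Z}e_Zf_Z\cdot\#\{i:\lambda_{Z,i}/e_Z+C\leq s\}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The sections in (1) are distinct connected components of $y^{-1}(B_H(s))$, which proves (1). By the inverse function theorem, there is $C$ such that the sections exist over $B_H(C)$ and take values in $B_Z(1)$. For $s>C$, the Schwarz lemma shows that they send $B_H(s)$ into $B_Z(e_Z(s-C))$. So (2) follows from (1) and \eqref{eq_discs}.
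\end{proof}

\section{Characteristic cycle and nearby cycles of twisted sheaves}

We use the singular support $SS$ and the characteristic cycle $CC$, together with Saito's Milnor formula and index formula \cite[Theorems 5.9 and 7.13]{Sa17b}.

\begin{lemma}\label{lem_CC}
Let $Z$ be a smooth irreducible divisor in a smooth variety $Y$ of dimension $n$, with complement $\jmath:Y-Z\to Y$. Let $m>2$ be a multiple of $p$. Let $f$ be a function on $Y-Z$ which is locally of the form $G/z^m$, where $z$ is an equation of $Z$ and $dG$ vanishes nowhere as a section of $T^*Y|_Z$. Let $L\subset T^*Y|_Z$ be the line bundle spanned by $dG$.

Then $\cN(f)$ has conductor $m$. For every local system $\cM$ on $Y-Z$ of conductor $<m$, the singular support of $\jmath_!(\cM\otimes\cN(f))$ lies in $T^*_YY\cup L$, and
$$CC(\jmath_!(\cM\otimes\cN(f)))=(-1)^n\rk\cM\cdot([T^*_YY]+m[L]).$$
\end{lemma}

\begin{proof}
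Consider a smooth curve mapping to $Y$, which meets $Z$ at a point $x$ with multiplicity $\nu$, and on which $dG$ does not vanish at $x$. On this curve, $(G-G(x))/z^m$ has a pole of order $\nu m-1$, which is prime to $p$. The function $G(x)/z^m$ is the $p$-th power of a function with a pole of order at most $\nu m/p<\nu m-1$. So the conductor of $\cN(f)$ on the curve is $\nu m$.

Hence $\cN(f)$ has conductor $m$, and it is \emph{$L$-isoclinic by restricting to curves} in the sense of \cite[Definition 5.7]{Hu}. By \cite[Propositions 5.17 and 5.18]{Hu}, the singular support of such a sheaf lies in $T^*_YY\cup L$, and tensoring with a local system $\cM$ of strictly smaller conductor preserves this inclusion and multiplies $CC$ by $\rk\cM$. The coefficient of $[L]$ for $\cN(f)$ is read off on a transversal curve, by \cite[Theorem 7.6]{Sa17b}.
\end{proof}

\begin{proposition}\label{prop_phase}
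Let $Y$ be an étale neighbourhood of the origin in the affine space with coordinates $w,u_1,\dots,u_{n-1}$, and put $Z:=\{w=0\}$. Let $G=\sum_{j<n}a_ju_j^{t_j}$, where $a_j\in k^\times$ and the $t_j\geq2$ are prime to $p$. Let $E$ be a positive integer and let $\cM$ be a local system on $Y-Z$ of conductor $<E$.

Then, near the origin, the nearby cycles of $\cM\otimes\cN(G/w^E)$ for the function $w$ are supported at the origin and concentrated in degree $n-1$. Their stalk $\mathcal V$ has dimension $\rk\cM\cdot\prod_{j<n}(t_j-1)$, and its logarithmic slopes are at most $E$.
\end{proposition}

\begin{proof}
For a smooth family over a curve and a sheaf which is locally constant off the special fibre, the logarithmic slopes of the nearby cycles are bounded by the highest logarithmic slope along that fibre \cite[Theorem 5.7]{HT21}. This gives the last assertion.

Make the radicial base change $w=v^{p^2}$ and put $m:=p^2E$. This changes neither the nearby cycles nor their slopes. By Recollection \ref{rec_semicontinuity}, the pullback $\cM'$ of $\cM$ has conductor $<m$. Twisting by the sheaf $\cN(v^{1-m})$, which comes from the base, only twists the Galois action. So we may study
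$$\mathcal G:=\cM'\otimes\cN((G+v)/v^m).$$
Lemma \ref{lem_CC} applies to $\mathcal G$, with $L$ spanned by $dG+dv$. The section $dv$ meets $L$ only above the origin, with multiplicity
$$\dim_kk[u]/(\partial_1G,\dots,\partial_{n-1}G)=\prod_{j<n}(t_j-1).$$
Thus $v$ is locally acyclic for $\jmath_!\mathcal G$ away from the origin. Since $\jmath_!\mathcal G$ is zero on the special fibre, its nearby and vanishing cycles agree. They are therefore supported at the origin. By perversity, they are concentrated in degree $n-1$.

The Milnor formula now says that $\mathcal V\otimes\cN(v^{1-m})$ has total dimension $m\cdot\rk\cM\cdot\prod_j(t_j-1)$. As $m-1>E$, all logarithmic slopes of this representation equal $m-1$. So its total dimension is also $m\dim\mathcal V$.
\end{proof}

\section{A growth estimate}

In this section $W\subset\bA^n$ is a dense affine open subset, and $\cL$ is a local system of rank $r$ on $W$.

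\begin{lemma}\label{lem_fourier}
Let $V$ be a finite-dimensional space of polynomials containing the linear forms. There are a dense open subset $V^\circ\subset V$ and an integer $\Phi_V$ with the following properties.
\begin{enumerate}
\item For $f\in V^\circ$, the complex $R\Gamma_c(W,\cL\otimes\cN(f))$ is concentrated in degree $n$, where it has dimension $\Phi_V$.
\item For every $f\in V$, we have $h^n_c(W,\cL\otimes\cN(f))\leq\Phi_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluation is an affine immersion $\iota:W\to V^\vee$, so $\iota_!\cL[n]$ is perverse. Its Fourier transform $\cP$ is perverse on $V$ by \cite{KL}, with stalk $R\Gamma_c(W,\cL\otimes\cN(f))[n+\dim V]$ at $f$. On a dense open subset, $\cP$ is a local system in degree $-\dim V$. This gives (1). By the cosupport condition, $\mathcal H^{-\dim V}\cP$ has no non-zero local section with nowhere dense support. As $V$ is normal, its stalks inject into its generic stalk. This gives (2).
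\end{proof}

\begin{recollection}\label{rec_GOS}
Let $\cP$ be a perverse sheaf on $\bA^1$. Let $\mathrm{Sl}(\cP)$ be the multiset of logarithmic slopes of $\mathcal H^{-1}\cP$ at $\infty$. The Grothendieck--Ogg--Shafarevich formula reads
$$\chi_c(\bA^1,\cP)=\mathrm a(\cP)+\sum_{s\in\mathrm{Sl}(\cP)}(s-1).$$
Here $\mathrm a(\cP)$ is a sum of étale local terms at the points of $\bA^1$, so it is unchanged by twisting with a rank one local system. Only $H^0_c$ and $H^1_c$ can be non-zero. The latter is a space of coinvariants of the generic stalk, so its dimension is at most the number of slopes equal to $0$.

Let $t\geq2$ be prime to $p$ and let $(a,b)\in k^2$ be general. Then $\cP\otimes\cN(ax^t+bx)$ has the slopes $\max(s,t)$, so its cohomology is concentrated in degree $0$. For a constructible complex $\cK$ with perverse cohomology sheaves $\cP^i$, we deduce
\begin{equation}\label{eq_GOS}
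h^i_c(\bA^1,\cK\otimes\cN(ax^t+bx))=\mathrm a(\cP^i)+\sum_{s\in\mathrm{Sl}(\cP^i)}(\max(s,t)-1).
\end{equation}
Note that $\mathrm{Sl}(\cP^i)$ consists of the slopes of $\mathcal H^{i-1}\cK$ at $\infty$.
\end{recollection}

\begin{proposition}\label{prop_growth}
Let $\lambda_1,\dots,\lambda_r$ be the logarithmic slopes of $\cL$ along $H$. For every real $\tau\geq4$, there is a polynomial $f$ of degree at most $\tau$ such that
$$h^n_c(W,\cL\otimes\cN(f))\geq h^n_c(W,\cL)+\sum_{i=1}^r\big((\tau-3)^n-(\lambda_i+3)^n\big)_+.$$
\end{proposition}

\begin{proof}
Choose linear coordinates such that the point at infinity $o_j$ of each coordinate axis lies in the open set $H^\circ$ of Recollection \ref{rec_slopes}. Call an integer an \emph{exponent} if it is at least $3$ and prime to $p$. For exponents $t_1,\dots,t_n$, let $\Phi(t_1,\dots,t_n)$ be the integer $\Phi_V$ attached to the span $V$ of the $x_j$ and the $x_j^{t_j}$. Put $\kappa(t):=\#\{i:c_{H,i}<t\}$.

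We claim that if $t<t'$ and $t_1,\dots,t_{n-1}\geq t$ are exponents, then
\begin{equation}\label{eq_step}
\Phi(t_1,\dots,t_{n-1},t')-\Phi(t_1,\dots,t_{n-1},t)\geq(t'-t)\,\kappa(t)\prod_{j<n}(t_j-1).
\end{equation}
Take a general $f'=\sum_{j<n}(a_jx_j^{t_j}+b_jx_j)$ and put $\cK:=Rx_{n!}(\cL\otimes\cN(f'))$. By \eqref{eq_GOS}, the left side of \eqref{eq_step} equals
$$\sum_s(\max(s,t')-\max(s,t)),$$
where $s$ runs over the logarithmic slopes of $\mathcal H^{n-1}\cK$ at $\infty$. All terms are non-negative. It is thus enough to find $\kappa(t)\prod_{j<n}(t_j-1)$ slopes which are at most $t$.

Put $e:=t_1\cdots t_{n-1}$ and $e_j:=et/t_j\leq e$. Make the tame base change $x_n=w^{-e}$, and use the coordinates $u_j:=w^{e_j}x_j$ on the fibres. Then
$$\sum_{j<n}a_jx_j^{t_j}=w^{-et}\sum_{j<n}a_ju_j^{t_j}.$$
The substitution extends across $w=0$ to the morphism
$$h:\bA^1\times\bA^{n-1}\to\bP^n,\qquad(w,u)\mapsto[w^e:u_1w^{e-e_1}:\dots:u_{n-1}w^{e-e_{n-1}}:1].$$
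It sends the origin to $o_n$, and $h^*H=e\cdot\{w=0\}$.

Étale locally at $o_n$, the sheaf $\cL\otimes\cN(\sum_{j<n}b_jx_j)$ has a direct summand of rank $\kappa(t)$ and conductor $<t$, because the linear twist has conductor at most $2$. By Recollection \ref{rec_semicontinuity}, the pullback $\cM$ of this summand has conductor $<et$. So Proposition \ref{prop_phase} applies with $E=et$.

Extend the pullback of $\cL\otimes\cN(f')$ by zero to $\bA^1\times\bP^{n-1}$, and let $\Psi$ be its nearby cycle complex for $w$. We have shown that, étale locally at $0\in\bP^{n-1}$, the complex $\Psi$ has an equivariant direct summand $\mathcal V[1-n]$ supported at $0$. Here $\mathcal V$ has dimension $\kappa(t)\prod_{j<n}(t_j-1)$ and slopes at most $et$. The equivariant composition
$$H^{n-1}_{\{0\}}(\bP^{n-1},\Psi)\to H^{n-1}(\bP^{n-1},\Psi)\to(\mathcal H^{n-1}\Psi)_0$$
depends only on the étale local structure of $\Psi$ at $0$, so its image contains $\mathcal V$. Hence $\mathcal V$ is a subquotient of the middle term. By proper base change, that term is the representation attached to $\mathcal H^{n-1}\cK$ at $\infty$, restricted to $k((w))$. Dividing the slopes by $e$ proves \eqref{eq_step}.

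The same inequality holds for each variable. Raising the $n$ exponents from $t$ to $t'$ one after the other, we get
$$\Phi(t',\dots,t')-\Phi(t,\dots,t)\geq\kappa(t)\big((t'-1)^n-(t-1)^n\big).$$
Let $t_0$ be the least exponent, and let $T$ be an exponent with $\tau-2<T\leq\tau$. Let $\theta_i$ be the least exponent greater than $c_{H,i}$, so that $\theta_i\leq\lambda_i+4$. Summing over consecutive exponents gives
$$\Phi(T,\dots,T)\geq\Phi(t_0,\dots,t_0)+\sum_i\big((T-1)^n-(\theta_i-1)^n\big)_+.$$
Finally, $\Phi(t_0,\dots,t_0)\geq h^n_c(W,\cL)$ by Lemma \ref{lem_fourier}(2).
\end{proof}

\section{Estimates on affine spaces}

In this section $\cL$ is a local system on $\bA^n$ with logarithmic slopes $\lambda_1\geq\dots\geq\lambda_r$ along $H$.

\begin{lemma}\label{lem_coarse}
We have
$$h^n_c(\bA^n,\cL)\leq\sum_{i=1}^r(\lambda_i+3)^n+r\big((\lambda_1+p+7)^n-(\lambda_1+3)^n\big).$$
\end{lemma}

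\begin{proof}
We first show that
\begin{equation}\label{eq_ceiling}
h^n_c(\bA^n,\cL)\leq r(\lambda_1+p+1)^n.
\end{equation}
Let $m$ be the least multiple of $p$ greater than $\lambda_1+2$, and let $f$ be a general polynomial of degree $m$. Write $f=G/z^m$ near a point of $H$. The vanishing of $dG$ at this point imposes $n$ independent conditions on $f$, whereas $\dim H=n-1$. So Lemma \ref{lem_CC} applies on $\bP^n$, with $L\simeq\cO_H(-m)$.

By the index formula, $(-1)^n\chi_c(\bA^n,\cL\otimes\cN(f))/r$ is the coefficient of $\xi^n$ in $(1-\xi)^{n+1}/(1-m\xi)$. This coefficient is
$$\frac{(m-1)^{n+1}+(-1)^n}{m}\leq(m-1)^n.$$
Lemma \ref{lem_fourier}, applied to the polynomials of degree at most $m$, now gives \eqref{eq_ceiling}.

Take $f$ as in Proposition \ref{prop_growth} with $\tau=\lambda_1+6$. The logarithmic slopes of $\cL\otimes\cN(f)$ are at most $\tau$. Applying \eqref{eq_ceiling} to this sheaf proves the lemma.
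\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_affine}]
We begin with \eqref{eq_individual} for $j=n$. Let $q$ be a power of $p$. We have $\wp_{q*}\Lambda=\bigoplus_{\alpha\in\mathbb F_q^n}\cN(\alpha\cdot x)$. Choose $b\in k^n$ such that all the linear forms $(b+\alpha)\cdot x$ lie in the open set given by Lemma \ref{lem_fourier}. Put $\cL_q:=\wp_q^*(\cL\otimes\cN(b\cdot x))$. Then
$$h^n_c(\bA^n,\cL_q)=\sum_\alpha h^n_c(\bA^n,\cL\otimes\cN((b+\alpha)\cdot x))\geq q^nh^n_c(\bA^n,\cL).$$
By Lemma \ref{lem_lang}, the $i$-th slope of $\cL_q$ is at most $1+q(\lambda_i-1)_+$. So Lemma \ref{lem_coarse} yields
$$q^nh^n_c(\bA^n,\cL)\leq\sum_i(4+q(\lambda_i-1)_+)^n+O(q^{n-1}),$$
with an implied constant independent of $q$. Dividing by $q^n$ and letting $q\to\infty$ settles the case $j=n$.

For $j<n$, we use Deligne's weak Lefschetz theorem \cite[\S3.4]{Ka93}, see also \cite[\S6]{HT}. For a local system on the complement of a hypersurface in $\bP^n$, it says that restriction to a general hyperplane is injective on $H^j$ when $j<n$. We thus restrict to a general affine subspace of dimension $j$. By Recollection \ref{rec_semicontinuity}(1), the slopes do not increase. This proves \eqref{eq_individual}.

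We turn to \eqref{eq_total}. For a perverse sheaf $\cP$ on $\bA^1$, Recollection \ref{rec_GOS} gives
$$b_c(\cP)=\chi_c(\cP)+2h^1_c(\cP)\leq\mathrm a(\cP)+\sum_{s\in\mathrm{Sl}(\cP)}(\max(s,2)-1).$$
Pullback by $\wp_p$ multiplies $\mathrm a(\cP)$ by $p$. By Herbrand's theorem, it changes a slope $s\geq1$ into $1+p(s-1)$ and leaves smaller slopes unchanged. Apply \eqref{eq_GOS} with $t=p+1$ and sum over the perverse cohomology sheaves. For every constructible complex $\cK$ on $\bA^1$ and general $(a,b)$, we obtain
$$p\cdot b_c(\cK)\leq b_c(\wp_p^*\cK\otimes\cN(ax^{p+1}+bx)).$$
Apply this successively to the direct images along $x_1,\dots,x_n$. We get
$$p^nb_c(\cL)\leq b_c(\wp_p^*\cL\otimes\cN(f))$$
for a Zariski dense set of polynomials $f=\sum_j(a_jx_j^{p+1}+b_jx_j)$. By Lemma \ref{lem_fourier}(1), we can choose $f$ such that only $h^n_c$ contributes to the right side. By Lemma \ref{lem_lang}, the $i$-th slope of $\wp_p^*\cL\otimes\cN(f)$ is at most $1+p\max(1,\lambda_i-1)$. So \eqref{eq_individual} for $j=n$ gives \eqref{eq_total}.
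\end{proof}

\begin{example}\label{ex_sharp}
Let $m\geq2$ be prime to $p$ and let $q$ be a power of $p$. The sheaf $\mathcal A:=\wp_{q*}\cN(x^m)$ on $\bA^1$ has rank $q$, and its cohomology is concentrated in degree $1$, of dimension $m-1$. Its pullback by $\wp_q$ has only the slope $m$, so $\mathcal A$ has only the slope $\lambda:=1+(m-1)/q$.

For $1\leq j\leq n$, the sheaf $\cL:=\pr_1^*\mathcal A\otimes\dots\otimes\pr_j^*\mathcal A$ on $\bA^n$ has slopes at most $\lambda$. By the Künneth formula,
$$h^j(\bA^n,\cL)=(m-1)^j=\rk\cL\cdot(\lambda-1)^j.$$
So all its slopes equal $\lambda$, and \eqref{eq_individual} is an equality. The same holds for direct sums of such sheaves with varying $m$ and $q$. These $\lambda$ are dense in $[1,\infty)$, so no smaller continuous function can replace $(\lambda-1)_+^j$. For $j=n$ and $\lambda\geq2$, the inequality \eqref{eq_total} is an equality as well, as it is for the constant sheaf.
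\end{example}

\section{Estimates for constructible sheaves}

\subsection*{Complements of hypersurfaces}

\begin{proposition}\label{prop_hypersurface}
Let $D\subset\bP^n$ be a reduced hypersurface of degree $d$ containing $H$, and let $\cL$ be a local system on $U:=\bP^n-D$. For $0\leq j\leq n$, we have
$$h^j(U,\cL)\leq d^{j-1}\sum_{Z\subset D}\deg Z\sum_i(\lambda_{Z,i}+3)^j.$$
\end{proposition}

\begin{proof}
The case $j=0$ is clear. By weak Lefschetz and Recollection \ref{rec_semicontinuity}(1), we may assume $j=n$.

Let $G_0$ be an equation of $D$. Choose forms $G_1,\dots,G_n$ of degree $d$ with no common zero on $D$. Put $q:=p^2$, $g_a:=G_a/G_0$ and $y_a:=g_a^q+x_a$ for $1\leq a\leq n$. The forms $G_0^qx_a$ vanish on $D$, so $y$ extends to a finite morphism $\bP^n\to\bP^n$ with $y^*H=qD$. Since $dy_a=dx_a$, the map $y:U\to\bA^n$ is finite étale. The divisors above $H$ are the components $Z$ of $D$, with
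$$e_Z=q,\qquad f_Z=(qd)^{n-1}\deg Z.$$

Let $P'$ be a tautological point of $Z$ above $P$, let $\rho$ be the absolute value at $P'$ of an equation of $Z$, and let $s>2$. The polydisc $\Delta:=\{|x_a-x_a(P')|\leq\rho^{s+1}\}$ is contained in $B_Z(s)$. For $Z=H$, this follows from \eqref{eq_ballH}. For $Z\neq H$, it holds because an irreducible polynomial varies by at most $\rho^{s+1}$ on $\Delta$ and has absolute value at least $\rho$ at $P'$.

As $g_a$ has at most a simple pole along $Z$, on $\Delta$ we have
$$|g_a^q-g_a(P')^q|\leq\rho^{q(s-1)}<\rho^{s+1}.$$
Hence $y$ maps $\Delta$ isomorphically onto the polydisc of radius $\rho^{s+1}$ centred at $P$. By \eqref{eq_ballH}, the latter is $B_H(1+(s+1)/q)$.

By Lemma \ref{lem_push}(1) and \eqref{eq_discs}, the slopes of $y_*\cL$ are thus bounded termwise by the numbers $1+(\lambda_{Z,i}+3)/q$, each repeated $q^nd^{n-1}\deg Z$ times. Apply \eqref{eq_individual} to $y_*\cL$. The powers of $q$ cancel.
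\end{proof}

\subsection*{Proof of Theorem \ref{thm_general}}
\emph{Dévissage.} Constants and functions $\mu$ obtained over finitely many schemes of finite type covering $S$ can be added. By noetherian induction and Chevalley's theorem, we may therefore replace $S$ by any integral $S$-scheme of finite type dominating one of its irreducible components.

Consider a geometric generic fibre of $X\to S$. Using separating transcendence bases, we can partition it into finitely many locally closed subvarieties $W$, each contained in a stratum and equipped with a finite étale map
$$g:W\to\bP^d-D.$$
Here $d=\dim W\leq n$, and $D$ is a hypersurface containing $H$ (empty if $d=0$). By spreading out, we may assume that these data exist over $S$. Then
$$h^j(X_{\bar s},\cF)\leq\sum_Wh^j_c(W_{\bar s},\cF).$$
The term of $W$ vanishes unless $d\leq j\leq2d$. In that case $e:=2d-j$ satisfies $e\leq\min(j,2n-j)$. The terms with $d=0$ are at most $r$. For $d>0$, Poincaré duality and Proposition \ref{prop_hypersurface} reduce us to proving
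\begin{equation}\label{eq_moment}
\sum_i(\lambda_{Z,i}(g_*\cF)+3)^e\leq C\sum_{i=1}^r(1+\mu(\cE_i))^e
\end{equation}
for every component $Z$ of $D_{\bar s}$.

\emph{Construction of $\mu$.} Let $T$ be the $S$-scheme of lines of $\bP^d_S$ not contained in $D$. For a geometric point $t$ of $T$, with corresponding line $l_t$, let $\Gamma_t$ be the smooth compactification of $g^{-1}(l_t-D)$. It maps to $l_t$, and it maps to $X$ by properness.

We claim that the Euler characteristic of $\Gamma_t$ is bounded independently of $t$, and that so is the torsion length of the pullback to $\Gamma_t$ of a given $\cE\in\mathrm{Coh}(X)$. Indeed, let $t$ be a geometric generic point of $T$. The curve $\Gamma_t$ and its two maps spread out to a smooth proper family over a dominant scheme of finite type. After shrinking, the pullback of $\cE$ is an extension of a vector bundle by a sheaf which is finite and flat over the base. Both quantities are then constant, and noetherian induction proves the claim.

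Let $\mu(\cE)\in\mathbb N$ be the supremum of the $\mathrm{tl}_x(\cE|_{\Gamma_t})$ over all $W$, $t$ and $x$, and extend $\mu$ linearly. By the Riemann--Hurwitz formula, the degree of the different of $\Gamma_t\to l_t$ is bounded by some constant $\sigma$.

\emph{Proof of \eqref{eq_moment}.} Take a general line $l_t$ over $\bar s$ and a point $x\in l_t\cap Z$. By Recollection \ref{rec_semicontinuity}(2), we have $\lambda_{Z,i}(g_*\cF)\leq\lambda_{x,i}(g_*\cF)+1$.

Let $x'\in\Gamma_t$ lie above $x$, with ramification index $e'$. Let $G_{x'}\subset G_x$ be the local Galois groups. The slopes of $g_*\Lambda$ at $x$ are at most its Swan conductor, hence at most $\sigma$. So for $s>\sigma$, the ramification group $G_x^s$ lies in $G_{x'}$. It then equals $G_{x'}^{\psi(s)}$, where the Herbrand function satisfies $\psi(s)\geq s$. It follows that the slopes of $g_*\cF$ at $x$ are bounded termwise by the numbers $\max(\sigma,\lambda_{x',i}(\cF))$, each repeated $e'$ times, as $x'$ varies.

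By hypothesis, $\sum_{i\leq a}\lambda_{x',i}(\cF)\leq\sum_{i\leq a}\mu(\cE_i)$ for all $a$. By the Tomić--Weyl inequality for weak majorization, this implies $\sum_i\phi(\lambda_{x',i})\leq\sum_i\phi(\mu(\cE_i))$ for every non-decreasing convex function $\phi$. Take $\phi(\lambda)=(\lambda+\sigma+4)^e$. The left side of \eqref{eq_moment} is then at most
$$\deg g\cdot\sum_{i=1}^r(\mu(\cE_i)+\sigma+4)^e.$$
This proves Theorem \ref{thm_general}. \qed

\subsection*{The smooth case}

\begin{lemma}\label{lem_polygon}
In the setting of Theorem \ref{thm_smooth}, the extension by zero of $\cL$ has slopes bounded by the $\cE_i:=(\lambda_i+p+2)\cdot\cO_D$.
\end{lemma}

\begin{proof}
Let $\gamma:\Gamma\to X$ be a smooth curve not contained in $D$, and let $x\in\Gamma$ have multiplicity $\nu>0$ in $\gamma^*D$. Working locally, we may assume that $D$ has an equation $z$ and that $\Gamma$ has an étale coordinate $\pi$ vanishing at $x$.

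Fix $a\leq r$, and let $t$ be the least multiple of $p$ greater than $\lambda_a+2$. For general $\alpha\in k$, consider $\pr_1^*\cL\otimes\cN(\alpha\pi/z^t)$ on $U\times\Gamma$. By Lemma \ref{lem_CC} and Recollection \ref{rec_semicontinuity}(1), its total dimension along each component of $D\times\Gamma$ is at most $\sum_i\max(\lambda_i+1,t)$.

On the graph of $\gamma$, the function $\pi/z^t$ has a pole of order $\nu t-1$, which is prime to $p$. So the total dimension at $x$ is $\sum_i\max(c_{x,i},\nu t)$, where the $c_{x,i}$ are the non-logarithmic slopes of $\gamma^*\cL$. Recollection \ref{rec_semicontinuity} gives
$$\sum_{i=1}^r\max(c_{x,i},\nu t)\leq\nu\sum_{i=1}^r\max(\lambda_i+1,t).$$
For $i>a$, the term on the right is $\nu t$ and the term on the left is at least $\nu t$. Hence
$$\sum_{i\leq a}c_{x,i}\leq\nu\sum_{i\leq a}\max(\lambda_i+1,t)\leq\nu\sum_{i\leq a}(\lambda_i+p+2).\qedhere$$
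\end{proof}

Theorem \ref{thm_smooth} follows from Lemma \ref{lem_polygon}, Theorem \ref{thm_general} and Poincaré duality. Now let $Y\subset U$ be closed of dimension $<n$. Applying Theorem \ref{thm_general} to the closure of $Y$ gives a constant $C_Y$, independent of $\cL$, with
\begin{equation}\label{eq_lower_dim}
b_c(Y,\cL)\leq C_Y\cdot r(1+\lambda_1)^{n-1}.
\end{equation}

\section{The optimal leading term}

In this section $X$ is projective. For $n=1$, Theorem \ref{thm_volume} follows from the Grothendieck--Ogg--Shafarevich and Riemann--Roch formulas, so we assume $n\geq2$.

\begin{recollection}\label{rec_fujita}
The volume is a continuous function of the numerical class, homogeneous of degree $n$. It does not decrease when an effective divisor is added, and $\vol(A)=A^n$ for $A$ ample.

We also use Fujita approximation in the form of Lazarsfeld and Mustaţă \cite[Theorem 3.5]{LM}, which holds in any characteristic. Let $W_\bullet$ be a graded linear series on a projective variety of dimension $d$, such that $W_b$ defines a birational map for all large $b$. Put $\vol(W_\bullet):=\limsup d!\dim W_b/b^d$. Then for $\eta>0$ and $b$ large, the image of the map defined by $W_b$ has degree at least $(1-\eta)\vol(W_\bullet)b^d$. This statement is insensitive to extending $k$.
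\end{recollection}

We first prove Theorem \ref{thm_volume}(1). Put $m:=\max(1,\lambda_1)$. Implied constants below do not depend on $\cL$. By Theorem \ref{thm_smooth} and duality, it is enough to show that for every $\varepsilon>0$ and all large $m$,
\begin{equation}\label{eq_goal}
h^n_c(U,\cL)\leq\sum_i\vol(R_i(\cL))+\varepsilon rm^n+O(rm^{n-1}).
\end{equation}
By \eqref{eq_lower_dim}, we may enlarge $D$, which does not change the $R_i(\cL)$. So we assume that there are an étale map $x:U\to\bA^n$ and a very ample divisor $A\geq D$ with support $D$, such that $A+Z$ is very ample for every component $Z$ of $D$. In particular $U$ is affine.

\begin{construction}\label{constr}
Let $F$ be an effective $\mathbb Q$-divisor with support $D$. For $b$ large and divisible, the space of functions $V:=H^0(X,bF)$ contains $1,x_1,\dots,x_n$ and generates the ring $\cO(U)$. Let $X_V$ be the closure of $U$ in the projective embedding defined by $V$. Then $X_V-U$ is the hyperplane section defined by $1\in V$.

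Choose $g_1,\dots,g_n\in V$ with no common zero on $X_V-U$, and put $y_a:=g_a^p+x_a$. Then $y$ extends to a finite morphism $X_V\to\bP^n$ with $y^*\cO(1)=\cO(p)$, and $y:U\to\bA^n$ is finite étale. If $f$ is a polynomial of degree at most $\tau$, the divisor of poles of $f\circ y$ on $X$ is at most $\tau pbF$.
\end{construction}

Fix an integer $N\geq2$. Put $\eta:=1/N$, $\delta:=\eta^2$ and $v(F):=\vol(F-\delta A)$. Let $\mathcal G$ be the finite set of $\mathbb Q$-divisors $F$ with coefficients in $\delta\mathbb Z$ such that $\eta D\leq F\leq A$.

\begin{lemma}\label{lem_volume_step}
Let $F$ and $F'=F+\delta Z$ lie in $\mathcal G$, where $Z$ is a component of $D$. Let $\cM$ be a local system of rank $r$ on $U$ having at least $\kappa$ logarithmic slopes $\leq m\cdot\mathrm{ord}_ZF$ along $Z$. If $m$ is large, independently of $\cM$, there is $\varphi\in\cO(U)$ with divisor of poles at most $mF'$ such that
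$$h^n_c(U,\cM\otimes\cN(\varphi))\geq h^n_c(U,\cM)+\kappa m^n(1-\eta)^n(v(F')-v(F))-O(rm^{n-1}).$$
\end{lemma}

\begin{proof}
Put $\Delta:=v(F')-v(F)\geq0$. If $\Delta=0$, take $\varphi=0$. Assume $\Delta>0$. For $b$ divisible by $N^2$, let $W_b$ be the image of $H^0(X,bF')$ in $H^0(Z,bF'|_Z)$.

Filtering by the order of vanishing along $Z$, we find
$$h^0(X,bF'-b\delta A)-h^0(X,bF-b\delta A)=\sum_{0\leq c<b\delta}\dim W_{b,c},$$
where $W_{b,c}$ is the restriction to $Z$ of $H^0(X,bF'-b\delta A-cZ)$. The divisor
$$b\delta A+cZ=(b\delta-c)A+c(A+Z)$$
is very ample. Multiplying by its sections shows that $\dim W_{b,c}\leq\dim W_b$, and that $W_b$ defines a birational map on $Z$ as soon as some $W_{b,c}$ is non-zero. The latter holds for large $b$, because $\Delta>0$. The displayed sum also gives $\vol(W_\bullet)\geq\Delta/(n\delta)$.

By Recollection \ref{rec_fujita}, we can perform Construction \ref{constr} for $F'$ in such a way that $Z$ maps birationally onto a component $Z_V$ of $X_V-U$ with
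$$\deg Z_V\geq(1-\eta)\,b^{n-1}\Delta/(n\delta).$$
These choices depend only on $F$ and $F'$. Put $\beta:=\mathrm{ord}_ZF'\geq\eta$. As $W_b\neq0$, the divisor $Z$ is not a fixed component of $|bF'|$. So $y$ sends $Z$ onto $H$ with
$$e_Z=pb\beta,\qquad f_Z=p^{n-1}\deg Z_V.$$

Put $\tau:=m/(pb)$. By Lemma \ref{lem_push}(2), the sheaf $y_*\cM$ has at least $\kappa e_Zf_Z$ slopes bounded by $\tau(1-\delta/\beta)+O(1)$. Apply Proposition \ref{prop_growth} to $y_*\cM$, and put $\varphi:=f\circ y$. Up to $O(rm^{n-1})$, the increase of $h^n_c$ is at least
$$\kappa e_Zf_Z\tau^n\big(1-(1-\delta/\beta)^n\big)=\kappa m^n\,\frac{\deg Z_V}{b^{n-1}}\,\beta\big(1-(1-\delta/\beta)^n\big).$$
Since $\delta/\beta\leq\eta$, we have $\beta(1-(1-\delta/\beta)^n)\geq n\delta(1-\eta)^{n-1}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_volume}]
(1) Let $E_i$ be the least element of $\mathcal G$ with $R_i(\cL)\leq mE_i$. Then $E_1\geq\dots\geq E_r$ and $E_i\leq R_i(\cL)/m+\eta D$. Choose a chain
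$$E_r=F_0\leq F_1\leq\dots\leq F_M=A$$
in $\mathcal G$ which passes through all the $E_i$, and in which each step adds $\delta$ times a component of $D$. Its length is at most $\#\mathcal G$.

Starting from $\cL_0:=\cL$, define $\cL_a:=\cL_{a-1}\otimes\cN(\varphi_a)$ by Lemma \ref{lem_volume_step} for the pair $(F_{a-1},F_a)$. By induction, $R_i(\cL_a)\leq m\max(E_i,F_a)$. So at step $a$ we may take $\kappa=\#\{i:E_i\leq F_{a-1}\}$. Summing over $a$ gives
\begin{equation}\label{eq_telescope}
h^n_c(U,\cL_M)\geq h^n_c(U,\cL)+m^n(1-\eta)^n\sum_i(v(A)-v(E_i))-O(rm^{n-1}).
\end{equation}

Now perform Construction \ref{constr} for $A$. Here $X_V=X$ and $y^*H=pbA$, so the divisors above $H$ are the components of $D$. The sheaf $y_*\cL_M$ has rank $r(pb)^nA^n$. Since $R_1(\cL_M)\leq mA$, Lemma \ref{lem_push}(2) bounds all its slopes by $m/(pb)+O(1)$. Theorem \ref{thm_affine} thus yields
$$h^n_c(U,\cL_M)\leq rm^nA^n+O(rm^{n-1}).$$
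Combine this with \eqref{eq_telescope} and $v(A)=(1-\delta)^nA^n$. We obtain
$$h^n_c(U,\cL)\leq m^n\sum_i\Big(\big(1-(1-\eta)^n(1-\delta)^n\big)A^n+\vol(R_i(\cL)/m+\eta D)\Big)+O(rm^{n-1}).$$
The divisors $R_i(\cL)/m$ lie between $0$ and $D$. By uniform continuity of the volume on compact sets, this gives \eqref{eq_goal} for $N$ large in terms of $\varepsilon$.

(2) We return to the original divisor $D$. By (1), it is enough to show that for every $\eta>0$ and all large $m$, there is $\varphi\in\cO(U)$ with poles at most $mR$ and
$$h^n_c(U,\cN(\varphi))\geq(1-\eta)\vol(R)m^n-O(m^{n-1}).$$
We may assume $\vol(R)>0$. By Recollection \ref{rec_fujita}, there is $b$ such that $V:=H^0(X,bR)$ maps $X$ birationally onto a variety of degree $d\geq(1-\eta)\vol(R)b^n$. General functions $g_1,\dots,g_n\in V$ then define a map $g:U\to\bA^n$ which is finite étale of degree $d$ above a dense affine open subset $W$.

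Apply Proposition \ref{prop_growth} to the fixed local system $g_*\Lambda$ on $W$, with $\tau=m/b$. We get a function $\varphi=f\circ g$ with poles at most $mR$ and
$$h^n_c(g^{-1}(W),\cN(\varphi))\geq d\,(m/b)^n-O(m^{n-1}).$$
By \eqref{eq_lower_dim}, replacing $g^{-1}(W)$ by $U$ changes the left side by $O(m^{n-1})$.

The case $\Lambda=\overline{\mathbb Q}_\ell$ follows, because the Euler characteristic is unchanged by reduction and all other Betti numbers are $O(m^{n-1})$ by Theorem \ref{thm_smooth}.
\end{proof}

\end{document}
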